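# Prescribed Spectral Gaps and Inverse Spectral Theory for Finitely Differentiable Quasi-Periodic Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Marchenko–Ostrovskii theorem for quasi-periodic Jacobi operators with Diophantine frequency of exponent $\tau$. Every sequence of gap heights with a finite moment of order $s>\tau$ is realized, and every reflectionless operator with the resulting spectrum has $C^r$ quasi-periodic coefficients for all $r<s$. No smallness is required. It follows that the lengths of all spectral gaps can be prescribed simultaneously. Conversely, within this class, gap decay of order $s$ forces $C^r$ regularity for all $r<s-\tau$, and the loss $\tau$ is optimal. The proof uses a linear integral equation on the slits of a comb.

## 1. Introduction

### 1.1. Motivation and main results

Let $a>0$ and $b$ be real continuous functions on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. This paper concerns the Jacobi operators
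$$
(J_{a,b,\theta}v)_n=a(\theta+n\alpha)v_{n+1}+a(\theta+(n-1)\alpha)v_{n-1}+b(\theta+n\alpha)v_n
$$
on $\ell^2(\mathbb Z)$. The case $a=1$, $b=V$ is the Schrödinger operator $H_{V,\alpha,\theta}$. We fix $\gamma>0$, $\tau\ge d$ and a frequency $\alpha$ with
$$
\operatorname{dist}(\langle m,\alpha\rangle,\mathbb Z)\ge\gamma|m|^{-\tau},\qquad m\in\mathbb Z^d\setminus\{0\}.
$$
Write $\Sigma$ for the spectrum, $N$ for the integrated density of states and $L$ for the Lyapunov exponent. The gap $G_m$ is the one on which $N=1-\{\langle m,\alpha\rangle\}$. If there is no such gap, we set $|G_m|=0$.

Cai, Gao and He [4] proved that $|G_m|\le|m|^{-(k-34\tau)}$ for small $C^k$ potentials. They also constructed potentials with $|G_m|\ge|m|^{-(1+\delta)k-6\tau}$ along a sparse sequence of labels. For periodic operators, such estimates are part of a complete correspondence: gaps can be chosen freely, and their decay determines the smoothness of the coefficients. We establish a quasi-periodic version of this correspondence.

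Call $(a,b)$ *normalized* if $\int\log a=\int b=0$. An affine change of the operator always achieves this. If $L=0$ on $\Sigma$, the *height* of $G_m$ is $h_m=\max_{\overline{G_m}}L$, with $h_m=0$ for a collapsed gap. The heights determine the spectrum $\Sigma(h)$ of a normalized pair through a conformal map, recalled in Section 2.2. Put
$$
\|h\|_s=\sum_{m\ne0}|m|^sh_m .
$$
For noninteger $r$, $C^r$ denotes the Hölder class.

**Theorem 1.1.** *Let $s>\tau$, and let $h=(h_m)$ be any nonnegative sequence with $\|h\|_s<\infty$.*

1. *There is a normalized pair $(a,b)$, of class $C^r$ for every $r<s$, with $L=0$ on the spectrum and with heights $h$. Its spectrum $\Sigma(h)$ is homogeneous, and it is purely absolutely continuous for every phase.*
2. *Every reflectionless Jacobi matrix with spectrum $\Sigma(h)$ equals $J_{a,b,0}$ for such a pair. In particular, every continuous normalized pair with $L=0$ on the spectrum and with heights $h$ is of class $C^r$ for every $r<s$.*
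3. *There is $C=C(h)$ such that $h_m\le C|m|^\tau|G_m|$ for all $m$.*

*If $h$ decays exponentially, all these pairs are real analytic.*

The next theorem concerns the lengths of the gaps.

**Theorem 1.2.** *Let $s>2\tau$.*

1. *Let $\ell_m\ge0$ and $\sum|m|^s\ell_m<\infty$. There is a pair $(a,b)$, of class $C^r$ for every $r<s-\tau$, with purely absolutely continuous spectrum and*
$$
|G_m|=\ell_m\qquad\text{for every }m\ne0 .
$$
*The pair can be chosen smooth if $\ell_m$ decays faster than every power, and analytic if $\ell_m$ decays exponentially. It can be chosen so that $\|a-1\|_{C^r}+\|b\|_{C^r}\to0$ as $\sum|m|^s\ell_m\to0$.*
2. *Suppose a continuous normalized pair has $L=0$ on $\Sigma$ and $\|h\|_\sigma<\infty$ for some $\sigma>\tau$. If $\sum|m|^s|G_m|<\infty$, then the pair is of class $C^r$ for every $r<s-\tau$.*
3. *Suppose $\operatorname{dist}(\langle q,\alpha\rangle,\mathbb Z)\le C|q|^{-\tau}$ for infinitely many $q$. Then some pair as in (2) has $\|h\|_{s-\tau}<\infty$ and $\sum|m|^s|G_m|<\infty$, while $a\notin C^r$ for every $r>s-\tau$.*

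Part (3) shows that the regularity in Theorem 1.1 and in Theorem 1.2(2) is optimal up to the endpoint. The loss of $\tau$ derivatives has no periodic counterpart.

For the Schrödinger operators of [4] we obtain a converse to the gap estimate.

**Corollary 1.3.** *Let $\tau>d$, let $k>182\tau+2$ be an integer, and let $\|V\|_{C^k}$ be sufficiently small.*

1. *If $s>2\tau$ and $\sum|m|^s|G_m|<\infty$, then $V\in C^r$ for every $r<s-\tau$. If the gaps decay exponentially, then $V$ is analytic.*
2. *If $V\notin C^r$ and $t>r+\tau+d$, then $|G_m|\ge|m|^{-t}$ for infinitely many $m$.*

Thus a lower bound with a purely additive loss holds for every small potential of limited smoothness, and not only for constructed examples.

The existence statements and the optimality example use both coefficients. We do not determine which gap sequences occur under the constraint $a=1$.

### 1.2. Inverse spectral theory

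Marchenko and Ostrovskii [17] characterized periodic spectra and the smoothness of periodic potentials by the heights of a comb. Trubowitz [22] related analyticity to exponential decay of the gaps, and Garnett and Trubowitz [12] showed that gap lengths can be prescribed. Pastur and Tkachenko [19] treated limit-periodic potentials with very fast periodic approximation.

Sodin and Yuditskii [20] proved that reflectionless Jacobi matrices with homogeneous spectrum are almost periodic. Once homogeneity is known, their theory gives continuous sampling functions in our setting. It gives no differentiability in the phase.

The closest results on regularity concern small analytic potentials on the line. Damanik and Goldstein [7] recovered exponential decay of the Fourier coefficients from that of the gaps. Damanik, Goldstein and Lukić [8] showed that the reflectionless isospectral potentials are again analytic and quasi-periodic. Both works use multiscale analysis and start from a given small analytic potential. Theorem 1.1 starts from arbitrary spectral data and reaches finite smoothness.

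### 1.3. Spectral gaps

Leguil, You, Zhao and Zhou [16] proved exponential upper bounds in the analytic case. Ge, You and Zhou [13] found the exact decay rate for the noncritical almost Mathieu operator with Diophantine frequency. Polynomial upper bounds for $C^k$ potentials are due to Cai and Wang [5] and to Cai, Gao and He [4]. The constructions of open gaps in [4], and the earlier ones surveyed there, control a selected set of labels. To our knowledge, Theorem 1.2(1) is the first result that prescribes every gap length of a smooth quasi-periodic operator.

### 1.4. Main ideas of the proof

We use the quasi-momentum as the spectral variable. The spectral curve then becomes a cylinder with explicit vertical slits, glued in pairs by translations. Suitably normalized Bloch functions are multiplied by constant unimodular factors across these slits. The phase $\theta$ enters only by multiplying the $m$-th factor by $e^{-2\pi i\langle m,\theta\rangle}$.

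This gives a linear integral equation on the slits. The Diophantine condition makes the interaction between different slits compact on an entire scale of $L^p$ spaces, and a positivity identity gives invertibility. A derivative in $\theta$ multiplies the $m$-th slit by a factor of size $|m|$. This multiplier lies in $L^s$ exactly when $\|h\|_s<\infty$, so Hölder's inequality gives all derivatives of order less than $s$.

Several ingredients are classical. The normalization of Bloch functions goes back to Kohn [15]. Riemann–Hilbert problems with constant jumps on gaps appear in Deift, Its and Zhou [9], and McLaughlin and Nabelek [18] use a Riemann–Hilbert problem for periodic infinite-gap operators. Our positivity argument is a standard vanishing lemma, and the orthonormal system in Section 4.2 is a form of the functional model of [20].

### 1.5. Organization of the paper

Section 2 recalls the results we use. Section 3 compares gap lengths with heights. Section 4 solves the integral equation and constructs the operators. Theorem 1.1 is proved in Section 5, and Theorem 1.2 and Corollary 1.3 in Section 6.

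## 2. Preliminaries

### 2.1. Reflectionless operators

General references are [6, 21]. For a normalized pair, $\Sigma=\operatorname{supp}dN$, and the Thouless formula reads
$$
L(z)=\int\log|z-x|\,dN(x).
$$
For $z\notin\Sigma$, the Weyl solutions, which are square summable at $+\infty$ or at $-\infty$, decay at the rate $L(z)$.

Let $g_{nn'}(z)$ be the matrix entries of $(J-z)^{-1}$. A Jacobi matrix is *reflectionless* if $\operatorname{Re}g_{nn}(x+i0)=0$ for all $n$ and almost every $x$ in its spectrum. By Kotani theory, if $L=0$ on $\Sigma$, then $J_{a,b,\theta}$ is reflectionless for almost every $\theta$.

A compact set $\Sigma$ is *homogeneous* if $|\Sigma\cap(x-t,x+t)|\ge ct$ for some $c>0$, all $x\in\Sigma$ and all $0<t<1$. For a gap $G$, let $\mathbb T_G$ be the circle formed by two copies $\overline G\times\{\pm\}$ glued at their endpoints.

**Theorem 2.1** (Sodin–Yuditskii [20]). *Let $\Sigma$ be homogeneous. Let $\mathcal R(\Sigma)$ be the set of reflectionless Jacobi matrices with spectrum $\Sigma$, with the topology of pointwise convergence. The divisor map $\mathcal R(\Sigma)\to\prod_G\mathbb T_G$ is a homeomorphism. Its $G$-coordinate is $(\mu,\pm)$ with $\mu\in G$ precisely when the Weyl solution at $\pm\infty$ with energy $\mu$ vanishes at $n=0$.*

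### 2.2. Combs

Put $u_m=\pi\{\langle m,\alpha\rangle\}$. For a nonnegative sequence $h$ tending to zero, let
$$
\Pi=\{u+iy:0<u<\pi,\ y>0\}\setminus\bigcup_m\big(u_m+i[0,h_m]\big).
$$
We use the following standard facts [11, 17]. There is a unique conformal map $E$ from $\Pi$ onto the lower half-plane with
$$
E(w)=e^{-iw}+O(e^{iw}),\qquad\operatorname{Im}w\to\infty .
$$
Its inverse is continuous up to $\mathbb R$ and has the form
$$
w(z)=i\int\log(z-x)\,dN_h(x). \tag{2.1}
$$
Here $dN_h$ is a probability measure supported on the compact set $\Sigma(h)=\{x:\operatorname{Im}w(x)=0\}$, which has capacity one. Its convex hull $[E_-,E_+]$ therefore has length at least $4$. The two sides of the $m$-th slit correspond to a gap $G_m=(E_m^-,E_m^+)$, and the tip corresponds to a point $c_m\in G_m$. If a normalized pair has $L=0$ on its spectrum and heights $h$, then $N=N_h$ and $\Sigma=\Sigma(h)$.

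Suppose $\sum h_m<\infty$. Then $\partial\Pi$ is locally rectifiable, so $w$ is locally absolutely continuous on $\mathbb R$ by the F. and M. Riesz theorem. Thus $dN_h$ is absolutely continuous, and $w'$ is real almost everywhere on $\Sigma(h)$. The exponential representation of the Herglotz function $iw'$ gives
$$
|w'(z)|^2=\frac1{|z-E_-||z-E_+|}\prod_m\frac{|z-c_m|^2}{|z-E_m^-||z-E_m^+|}. \tag{2.2}
$$

### 2.3. Smirnov classes and the Hilbert transform

Assume $\sum h_m<\infty$. On the cylinder $\mathbb C/2\pi\mathbb Z$, put $\mathbb B=\mathbb R/2\pi\mathbb Z$ and
$$
S_m^\pm=\pm u_m+i[-h_m,h_m],\qquad S_m=S_m^+\cup S_m^-,\qquad S=\bigcup_{h_m>0}S_m .
$$
Let $\Omega^\pm$ be the upper and lower half-cylinders with $S$ removed and the point $\pm i\infty$ added. In the coordinate $e^{\pm iw}$, each is a disc with radial slits of finite total length.

If $\varphi$ is a Riemann map onto this slit disc, the Smirnov class $\mathcal E^p(\Omega^\pm)$ consists of the functions $F$ with $(F\circ\varphi)(\varphi')^{1/p}\in H^p$; see [10, Chapter 10]. It contains the bounded holomorphic functions and is complete in the boundary $L^p$ norm, where both sides of each slit are counted. Cauchy's theorem and integral formula hold in $\mathcal E^1$. A function in $\mathcal E^1$ that vanishes on a boundary set of positive length is zero.

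On $[-1,1]$ consider
$$
\mathsf Hf(y)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_{-1}^1\frac{f(y')}{y'-y}\,dy',\qquad\rho(y)=1-y^2 .
$$

**Lemma 2.2.** *For $1<p<\infty$, the operators $\mathsf H$ and $(\mathsf H\pm i)^{-1}$ are bounded in the norm $\|\rho^{1/3}f\|_{L^p(\rho^{-2/3}dy)}$.*

*Proof.* By Khvedelidze's theorem [14], $\mathsf H$ is bounded in the norm $\|(1-y)^{e_1}(1+y)^{e_2}f\|_{L^p}$ when $0<e_j+1/p<1$. Carleman's inversion formula is
$$
(\mathsf H\pm i)^{-1}=\tfrac12\big(\beta^{\pm1}\mathsf H\beta^{\mp1}\mp i\big),\qquad\beta=\Big(\frac{1-y}{1+y}\Big)^{1/4}.
$$
Our norm has $e_j+1/p=\frac13+\frac1{3p}\in(\frac13,\frac23)$. This number remains in $(0,1)$ after a shift by $\pm\frac14$. ∎

## 3. Geometry of the comb

Order the labels with $h_m>0$ by nondecreasing $|m|$. The words *earlier* and *later* refer to this order. Put
$$
\delta_m=\pi\gamma(2|m|)^{-\tau},\qquad\epsilon_m=h_m/\delta_m .
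$$
By the Diophantine condition, the points $\pm u_m$ are at distance at least $\delta_m$ from each other, from $0$ and $\pi$, and from $\pm u_n$ for every earlier $n$.

Let $F_m$ be the union of $(-\infty,E_-]$, $[E_+,\infty)$ and the closures of the gaps earlier than $G_m$. Put $d_m=\operatorname{dist}(G_m,F_m)>0$.

**Lemma 3.1.** *Suppose $\epsilon=\sum\epsilon_m<\infty$. Then:*

1. *$|G_m|\le C\epsilon_md_m$;*
2. *$\Sigma(h)$ is homogeneous;*
3. *$|w(z)-w(z')|\le C|z-z'|^{1/2}$;*
4. *$h_m\le C|G_m|/\delta_m$.*

*If $\epsilon\le1/100$, the constants $C$ are absolute.*

*Proof.* (1) Consider the semicircles $|w-u_m|=t$ with $h_m<t<\delta_m$. They miss the $m$-th slit and all earlier slits. A later slit $n$, at distance $t_0\ge\delta_n$ from $u_m$, meets only those with $t_0\le t\le(t_0^2+h_n^2)^{1/2}$. These radii have $dt/t$-measure at most $\epsilon_n$. The remaining semicircles are crosscuts of $\Pi$, and their family has modulus at least $\pi^{-1}(\log(1/\epsilon_m)-\epsilon)$.

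Their images separate $G_m$ from $F_m$ in the half-plane. By reflection and Teichmüller's ring estimate [1, Chapter 4], such a family has modulus at most $\pi^{-1}\log\big(16(1+d_m/|G_m|)\big)$. Hence
$$
16\big(1+d_m/|G_m|\big)\ge e^{-\epsilon}/\epsilon_m .
$$
This proves (1) whenever $\epsilon_m\le e^{-\epsilon}/32$. There are only finitely many other labels, and none if $\epsilon\le1/100$.

(2) Let $x\in\Sigma(h)$, and regard the two unbounded gaps as earlier than all others. Among the gaps meeting $(x-t,x+t)$, the earliest lies on one side of $x$. Each of the others has $d_n\le2t$, and hence $|G_n|\le2C\epsilon_nt$. For small $t$, the condition $d_n\le2t$ excludes any prescribed finite set of labels. The total length of these other gaps is then at most $t/2$, uniformly in $x$. Thus $|\Sigma(h)\cap(x-t,x+t)|\ge t/2$ for small $t$.

(3) Put $D_n=\operatorname{dist}(z,F_n)$ and $D_n'=\operatorname{dist}(z,G_n)$. The $n$-th factor in (2.2) is at most $1+|G_n|/D_n'$. By (1), $|G_n|\le C\epsilon_n(D_n+D_n')$. Therefore
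$$
1+\frac{|G_n|}{D_n'}\le(1+2C\epsilon_n)\frac{D_n}{\min(D_n,D_n')} .
$$
The last denominator is the value of $D$ for the next label, so these bounds telescope. Including the factor from $E_\pm$, we obtain
$$
\frac1{|z-E_-||z-E_+|}\prod_{n\text{ earlier than }m}\frac{|z-c_n|^2}{|z-E_n^-||z-E_n^+|}\le\frac C{\operatorname{dist}(z,F_m)} . \tag{3.1}
$$
The same telescoping over all labels gives $|w'(z)|\le C|\operatorname{Im}z|^{-1/2}$, which implies (3).

(4) The values of $\operatorname{Re}w$ on $G_m$ and on $F_m$ differ by at least $\delta_m$. So (3) gives $d_m\ge c\delta_m^2$. For $x\in G_m$, each later factor in (2.2) is at most $1+C\epsilon_n$ by (1). Together with (3.1), this yields
$$
2h_m=\int_{G_m}|w'(x)|\,dx\le\frac C{\sqrt{d_m}}\int_{G_m}\frac{|G_m|\,dx}{\sqrt{(x-E_m^-)(E_m^+-x)}}\le\frac{C|G_m|}{\delta_m}. \qquad∎
$$

**Lemma 3.2.** *Suppose $\sum\bar h_m/\delta_m\le1/100$. Then each $|G_m|$ is continuous on $\prod_n[0,\bar h_n]$ in the product topology.*

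*Proof.* Let $h^{(j)}\to h$. By Carathéodory's kernel theorem and Lemma 3.1(3), the corresponding maps $w^{(j)}$ converge to $w$ uniformly on compact subsets of the closed half-plane.

The level set $\{x:\operatorname{Re}w(x)=u_m\}$ is $\overline{G_m}$, or a single point if the gap is collapsed. This gives upper semicontinuity.

On a compact subinterval of $G_m$ we have $\operatorname{Im}w^{(j)}\ge c>0$ for large $j$. The subinterval then lies in one gap of $\Sigma(h^{(j)})$. Its label belongs to the finite set $\{n:\bar h_n\ge c\}$, and convergence of $\operatorname{Re}w^{(j)}$ forces it to be $m$. This gives lower semicontinuity. ∎

## 4. A Riemann–Hilbert problem on the comb

Throughout this section, $s>\tau$ and $\|h\|_s<\infty$. Constants may depend on $h$.

### 4.1. The integral equation

Let $\mathcal Z$ be the compact torus of sequences $\zeta=(\zeta_m)$ with $|\zeta_m|=1$, indexed by the labels with $h_m>0$. Denote by $\mathcal H(\zeta)$ the space of functions $\chi$ that belong to $\mathcal E^2(\Omega^+)$ and $\mathcal E^2(\Omega^-)$, have equal boundary values from the two sides of $\mathbb B$, and satisfy
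$$
\chi(u_m\mp0+iy)=\pm\zeta_m\,\chi(-u_m\pm0+iy),\qquad|y|<h_m . \tag{4.1}
$$
All boundary identities are understood almost everywhere.

We regard a function on $S_m$ as a $\mathbb C^2$-valued function of $y$, with components on $S_m^+$ and $S_m^-$. In terms of left and right boundary values, (4.1) is
$$
\chi_L=U\chi_R,\qquad U|_{S_m}=\begin{pmatrix}0&\zeta_m\\-\zeta_m^{-1}&0\end{pmatrix},\qquad U^2=-1 .
$$

For $f\in L^2(S)$ define
$$
\mathcal Cf(w)=\frac1{2\pi}\int_S\frac{i\,f(w')}{e^{i(w'-w)}-1}\,dy' .
$$
Write the principal value of $2\mathcal C$ on $S$ as $\mathsf H+\mathsf K$, where $\mathsf H$ is the finite Hilbert transform on each segment separately. The kernel of $\mathsf K$ is bounded by $C$ within one segment, and by $C/|w-w'|$ between different segments. Distances are measured on the cylinder.

On $S_m$ put $\rho=1-y^2/h_m^2$ and $d\nu=\rho^{-2/3}dy$. Let $X_p$ be the space with norm
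$$
\|f\|_{X_p}=\|\rho^{1/3}f\|_{L^p(\nu)} .
$$
Then $\nu(S_m)$ is a fixed multiple of $h_m$, and $X_2=L^2(S)$. Moreover, $X_p\subset X_q\subset L^1(S)$ for $p\ge q>1$.

We have
$$
\nu\{w\in S:|w-u|<t\}\le Ct,\qquad u\in\mathbb B,\ t>0. \tag{4.2}
$$
Indeed, any one segment contributes at most $Ct$. Except for one with the earliest label, every segment meeting the disc has $\delta_m\le2t$. It therefore contributes at most $C\epsilon_mt$.

**Lemma 4.1.** *For $1<p<\infty$, the operator $\mathsf K$ is compact on $X_p$. Its norm tends to zero as $\|h\|_s\to0$.*

*Proof.* After conjugation by $\rho^{1/3}$, the kernel with respect to $\nu$ satisfies the same bounds, since $\rho\le1$. Let $\mathsf K_j$ be the part in which the later of the two labels satisfies $2^j\le|n|<2^{j+1}$. Its kernel is bounded, so $\mathsf K_j$ is compact. Put
$$
\eta_j=\sum_{2^j\le|n|<2^{j+1}}\epsilon_n\le C\,2^{-j(s-\tau)}\|h\|_s .
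$$

First take the part of $\mathsf K_j$ in which the source $w'\in S_n$ has the later label, or the two labels agree. The kernel is at most $C/\delta_n$, so its integral in $w'$ is at most $C\eta_j$.

Now fix $w'$, and let $u'$ be the midpoint of its segment. If $w$ lies on a different segment whose label is not later, then
$$
\delta_n\le|w-u'|\le|w-w'|+h_n\le C|w-w'| .
$$
By (4.2), the integral of the kernel in $w$ is at most $C(1+j)$. For the other part of $\mathsf K_j$, the two estimates are interchanged. Schur's test gives
$$
\|\mathsf K_j\|_{X_p\to X_p}\le C(1+j)\big(\eta_j^{1/p}+\eta_j^{1-1/p}\big). \tag{4.3}
$$
These bounds are summable. Their constants are uniform for $\|h\|_s\le1$. ∎

By (4.2), arc length on $S$ is a Carleson measure. The dual of Carleson's embedding theorem shows that $\mathcal C:L^2(S)\to L^2(\mathbb B)$ is bounded.

If $f$ is smooth and compactly supported inside finitely many segments, then $\mathcal Cf$ is bounded and obeys Plemelj's formulas. Passing to limits, we find that for every $f\in L^2(S)$ and $c\in\mathbb C$, the function $\chi=c+\mathcal Cf$ belongs to both Smirnov classes and has matching values on $\mathbb B$. It satisfies
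$$
\chi(i\infty)=c,\qquad\chi_L-\chi_R=f,\qquad\chi_L+\chi_R=2c+(\mathsf H+\mathsf K)f .
$$
Conversely, Cauchy's formula shows that every function in both Smirnov classes with matching values on $\mathbb B$ has this form.

Since $U^2=-1$, the condition $\chi_L=U\chi_R$ is equivalent to $\chi_L+\chi_R=-Uf$. Hence $c+\mathcal Cf\in\mathcal H(\zeta)$ if and only if
$$
A(\zeta)f=-2c,\qquad A(\zeta)=U+\mathsf H+\mathsf K . \tag{4.4}
$$

**Proposition 4.2.** *For $1<p<\infty$, the operator $A(\zeta)$ is invertible on $X_p$, with inverse bounded uniformly in $\zeta$. There is a unique $\chi(\cdot\,;\zeta)\in\mathcal H(\zeta)$ with $\chi(i\infty;\zeta)=1$. Its density $f(\zeta)\in X_p$ is continuous in $\zeta$, and*
$$
\Lambda(\zeta):=\chi(-i\infty;\zeta)>0,\qquad\chi(-\bar w;\zeta)=\overline{\chi(w;\zeta)} . \tag{4.5}
$$

*Proof.* The operators $U$ and $\mathsf H$ commute. By Lemma 2.2 and scaling,
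$$
\mathsf T(\zeta):=(U+\mathsf H)^{-1}=(\mathsf H-U)(1+\mathsf H^2)^{-1}
$$
is uniformly bounded on $X_p$. Thus $A=(U+\mathsf H)(1+\mathsf T\mathsf K)$ is Fredholm of index zero.

Write $F^\#(w)=\overline{F(\bar w)}$. If $F$ and $G$ satisfy (4.1), then $P=FG^\#$ satisfies
$$
P(u_m\mp0+iy)=P(-u_m\pm0+iy). \tag{4.6}
$$
The integrals of $P\,dw$ along the sides of $S_m^+$ and $S_m^-$ therefore cancel in each half-cylinder. Cauchy's theorem in $\Omega^+$ gives, for $\chi\in\mathcal H(\zeta)$,
$$
\frac1{2\pi}\int_{\mathbb B}|\chi|^2\,du=\chi(i\infty)\,\overline{\chi(-i\infty)} . \tag{4.7}
$$
If $\chi(i\infty)=0$, then $\chi$ vanishes on $\mathbb B$, and hence everywhere. So $A$ is injective on $X_2$, and thus invertible on $X_p$ for $p\ge2$. For $p<2$, its range is closed and contains the dense subspace $X_2$. It is therefore invertible there too.

The map $\zeta\mapsto\mathsf T(\zeta)$ is strongly continuous, so $\mathsf T(\zeta)\mathsf K$ is norm continuous. Compactness of $\mathcal Z$ gives the uniform bound, and $f=-2(1+\mathsf T\mathsf K)^{-1}\mathsf T1$ is continuous.

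Positivity of $\Lambda$ follows from (4.7). Finally, $\overline{\chi(-\bar w)}$ also satisfies (4.1) and equals $1$ at $i\infty$. Uniqueness gives the symmetry. ∎

Expand $\chi=1+\chi_1e^{iw}+O(e^{2iw})$ at $i\infty$. The formula for $\mathcal C$ gives
$$
\Lambda=1-\frac i{2\pi}\int_Sf\,dy,\qquad\chi_1=\frac i{2\pi}\int_Sf\,e^{-iw}\,dy . \tag{4.8}
$$
By (4.5), $\chi_1$ is real.

### 4.2. The Jacobi matrix

For $\theta\in\mathbb T^d$ put $\zeta(\theta)=(\zeta_me^{-2\pi i\langle m,\theta\rangle})_m$. For fixed $\zeta$, abbreviate $\Lambda(\zeta(\theta))$ to $\Lambda(\theta)$, and likewise for $\chi_1$. Define the normalized pair
$$
a(\theta)=\Big(\frac{\Lambda(\theta)}{\Lambda(\theta+\alpha)}\Big)^{1/2},\qquad b(\theta)=\chi_1(\theta)-\chi_1(\theta-\alpha). \tag{4.9}
$$
Let $J(\zeta)=J_{a,b,0}$. Then $J_{a,b,\theta}=J(\zeta(\theta))$. Also set
$$
\Psi_n(w)=e^{inw}\,\frac{\chi(w;\zeta(n\alpha))}{\sqrt{\Lambda(n\alpha)}} .
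$$
Since $2u_m\equiv2\pi\langle m,\alpha\rangle\pmod{2\pi}$, every $\Psi_n$ satisfies (4.1) with the same $\zeta$.

Extend $E$ to both half-cylinders by $E(-\bar w)=E(\bar w)=\overline{E(w)}$. Its boundary values are real, agree on the two sides of $\mathbb B$, and satisfy (4.6). It takes every nonreal value exactly once in $\Omega^+$.

**Proposition 4.3.** *The matrix $J(\zeta)$ is reflectionless and has purely absolutely continuous spectrum $\Sigma(h)$. The pair (4.9) has $L=0$ on the spectrum and heights $h$. Moreover, $J(\zeta)\Psi(w)=E(w)\Psi(w)$, and*
$$
g_{nn'}(E(w))=\frac{i\,\Psi_n(w)\Psi_{n'}(-w)}{E'(w)},\qquad n\ge n',\quad w\in\Omega^+,\quad E(w)\notin\mathbb R . \tag{4.10}
$$

*Proof.* Write $\Lambda_n=\Lambda(n\alpha)$ and $\psi_n=\sqrt{\Lambda_n}\,\Psi_n$. Consider
$$
e^{-inw}\Big(E\psi_n-\psi_{n-1}-b(n\alpha)\psi_n-\frac{\Lambda_n}{\Lambda_{n+1}}\psi_{n+1}\Big).
$$
Multiplication by $E$ preserves (4.1). At $i\infty$, the terms of order $e^{-iw}$ and of order $1$ cancel, by the definition of $b$. At $-i\infty$, the terms of order $e^{iw}$ cancel. The expression thus belongs to $\mathcal H(\zeta(n\alpha))$ and vanishes at $i\infty$. It is zero, which proves the eigenvalue equation.

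For $n\ge n'$, apply Cauchy's theorem to $\Psi_n\Psi_{n'}^\#$ in $\Omega^+$. The slit integrals cancel by (4.6), and we get
$$
\frac1{2\pi}\int_{\mathbb B}\Psi_n\overline{\Psi_{n'}}\,du=\delta_{nn'} .
$$
Sending the $n$-th basis vector to $\Psi_n$ therefore identifies $J(\zeta)$ with a restriction of multiplication by $E$ on $L^2(\mathbb B,du/2\pi)$. Since $dN_h$ is absolutely continuous, so is the spectrum.

The same contour argument for $\Psi_n\Psi_{n'}^\#/(E-z)$ picks up one residue. Since $\Psi_{n'}^\#(w)=\Psi_{n'}(-w)$, it gives (4.10). On $\mathbb B$ we have $\Psi_n\Psi_n^\#=|\Psi_n|^2$, and $w'$ is real almost everywhere on $\Sigma(h)$. Hence $g_{nn}$ has purely imaginary boundary values almost everywhere on $\Sigma(h)$.

For $w\in\Pi$ we have $g_{00}(E(w))\ne0$. By (4.10), the continuous function $\zeta\mapsto\chi(w;\zeta)$ has no zero. Consequently, $\Psi(w)$ is the Weyl solution at $+\infty$, and $L(E(w))=\operatorname{Im}w$. Comparing the Thouless formula with (2.1) gives $N=N_h$. This identifies the spectrum, the labels and the heights. ∎

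### 4.3. Regularity in the phase

**Proposition 4.4.** *For every $\zeta$, the pair (4.9) is of class $C^r$ for every $r<s$. As $\|h\|_s\to0$, it tends to $(1,0)$ in $C^r$. If $h$ decays exponentially, it is real analytic.*

*Proof.* By (4.8), it suffices to prove the corresponding statements for $\theta\mapsto f(\zeta(\theta))$ with values in some $X_q$, $q>1$.

Let $\mathfrak m$ be the function on $S$ that equals $|m|$ on $S_m$. Then $\int\mathfrak m^s\,d\nu=C\|h\|_s$. By Hölder's inequality, multiplication by $\mathfrak m^t$ is bounded from $X_p$ to $X_q$ when
$$
\frac1q=\frac1p+\frac ts<1 . \tag{4.11}
$$
Write $r=j+\sigma$ with $j$ an integer and $0\le\sigma<1$. Choose $p$ with $1/p+r/s<1$.

First let only finitely many $\zeta_m$ depend on $\theta$, keeping the others fixed. Then $f=-2A^{-1}1$ is smooth in $\theta$. Each derivative of order at most $j$ is a finite linear combination of terms
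$$
A^{-1}(\partial^{\beta_1}U)A^{-1}\cdots(\partial^{\beta_l}U)A^{-1}1,\qquad|\beta_1|+\dots+|\beta_l|\le j . \tag{4.12}
$$
Pointwise on $S$,
$$
|\partial^\beta U|\le C\mathfrak m^{|\beta|},\qquad|\partial^\beta U(\theta)-\partial^\beta U(\theta')|\le C\mathfrak m^{|\beta|+\sigma}|\theta-\theta'|^\sigma .
$$
We also have
$$
A(\theta)^{-1}-A(\theta')^{-1}=A(\theta)^{-1}\big(U(\theta')-U(\theta)\big)A(\theta')^{-1}.
$$
Start from $1\in X_p$, and apply (4.11) and Proposition 4.2 alternately. The total power of $\mathfrak m$ in (4.12), or in its Hölder difference quotient, is at most $r$. Thus $f$ is bounded in $C^r(\mathbb T^d,X_q)$, where $1/q=1/p+r/s$. The bound does not depend on how many coordinates vary.

As that number tends to infinity, the functions converge uniformly. Since $r<s$ is arbitrary, this proves the first assertion. As $\|h\|_s\to0$, both $\|\mathsf K\|$ and $\|1\|_{X_p}$ tend to zero. This proves the second.

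Now suppose $h$ decays exponentially, and put $D=e^{\eta\mathfrak m}$. For small $\eta>0$, (4.3) shows that $D\mathsf KD$ is compact on $X_2$, and we have $D1\in X_2$. The explicit formula for $\mathsf T$ shows that $\widehat{\mathsf T}(\theta)=D^{-1}\mathsf T(\zeta(\theta))D^{-1}$ is bounded and holomorphic in a complex strip.

The substitution $f=D\hat f$ turns (4.4), with $c=1$, into
$$
\big(1+\widehat{\mathsf T}(\theta)\,D\mathsf KD\big)\hat f=-2\widehat{\mathsf T}(\theta)D1 .
$$
For real $\theta$, a homogeneous solution gives $f=-\mathsf TD^{-1}(D\mathsf KD)\hat f\in X_2$ with $Af=0$. The operator on the left is therefore invertible on the real torus, and hence in a complex neighbourhood of it. The functionals (4.8) are bounded in $\hat f$ because $D1\in X_2$. This proves analyticity. ∎

## 5. Proof of Theorem 1.1

It remains to show that the construction gives every reflectionless operator with spectrum $\Sigma(h)$.

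**Proposition 5.1.** *The continuous map $J:\mathcal Z\to\mathcal R(\Sigma(h))$ is onto.*

*Proof.* The set $\Sigma(h)$ is homogeneous by Lemma 3.1, so Theorem 2.1 applies. The image of $J$ is compact. It is therefore enough to realize every divisor $(\mu_m,\pm)_m$ with $\mu_m\in G_m\setminus\{c_m\}$, since these divisors are dense.

Choose a point $w_m$ on a side of $S_m^+$ with $E(w_m)=\mu_m$ and $0<|\operatorname{Im}w_m|<h_m$. Take $\operatorname{Im}w_m$ to have the sign prescribed by the divisor. No other slit meets a small neighbourhood of $w_m$. By (4.1), each $\Psi_n$ continues holomorphically across the slit there, and it depends continuously on $\zeta$.

Formula (4.10) extends to these points, and $E'(w_m)\ne0$. If $\Psi_0(w_m)=\Psi_1(w_m)=0$, then every $\Psi_n(w_m)$ vanishes, and so does the resolvent at $\mu_m$. This is impossible. Thus $\Psi(w_m)$ is the Weyl solution at the prescribed end. We must find $\zeta$ such that $\Psi_0(w_m)=0$ for all $m$.

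By (4.1) and (4.5), there is a sign $\varsigma_m$, depending only on the side, such that
$$
\Psi_n(w_m)=\varsigma_m\zeta_m\overline{\Psi_n(w_m)},\qquad n\in\mathbb Z . \tag{5.1}
$$
In particular, $(\Psi_0,\Psi_1)(w_m)$ is a nonzero multiple of a real vector.

Put $Z(w,\zeta)=\Psi_0(w)-i\Psi_1(w)$. On $\Pi$ and on its mirror image in $\mathbb R$, the ratio $\Psi_1/\Psi_0$ is a ratio of consecutive values of a Weyl solution at a nonreal energy. It is therefore nonreal. The expansions at $\pm i\infty$ show that its imaginary part is positive. Hence $Z\ne0$ on both domains, and also at $w_m$.

Join $w_m$ to $i\infty$ or $-i\infty$ inside the corresponding domain. Far along this path, the argument of $Z(w,\cdot)$ is nearly constant on $\mathcal Z$. By homotopy, $Z(w_m,\cdot)$ has a continuous argument $\vartheta_m:\mathcal Z\to\mathbb R$.

By (5.1), at $w_m$ we have $\Psi_0+i\Psi_1=\varsigma_m\zeta_m\overline Z$. So $\Psi_0(w_m)=0$ is equivalent to
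$$
\zeta_m=-\varsigma_me^{2i\vartheta_m(\zeta)} .
$$
Write $-\varsigma_m=e^{i\omega_m}$ and $\zeta_m=e^{i\phi_m}$. The continuous map
$$
(\phi_m)_m\longmapsto\big(\omega_m+2\vartheta_m(e^{i\phi})\big)_m
$$
takes its values in a product of compact intervals. By the Schauder–Tychonoff theorem it has a fixed point, which gives the required $\zeta$. ∎

*Proof of Theorem 1.1.* Part (1) follows from Propositions 4.3 and 4.4 and Lemma 3.1(2). Part (3) is Lemma 3.1(4). The first assertion of (2) follows from Proposition 5.1.

Let a continuous normalized pair have $L=0$ on its spectrum and heights $h$. By Kotani theory, $J_{a,b,\theta_0}\in\mathcal R(\Sigma(h))$ for some $\theta_0$. This matrix equals some $J(\zeta)$. Since $\{n\alpha\}_{n\in\mathbb Z}$ is dense in $\mathbb T^d$, the functions $a(\theta_0+\cdot)$ and $b(\theta_0+\cdot)$ coincide with the pair (4.9). Proposition 4.4 gives their regularity, including analyticity when $h$ decays exponentially. ∎

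## 6. Proofs of Theorem 1.2 and Corollary 1.3

### 6.1. Prescribed lengths and the converse

*Proof of Theorem 1.2(1).* Multiplying an operator by a positive constant multiplies all its gap lengths by that constant. We may therefore assume that $\sum|m|^s\ell_m$ is small.

Let $C_0$ be the absolute constant in Lemma 3.1(4), and put $\bar h_m=C_0\ell_m/\delta_m$. Since $s>2\tau$, we may assume $\sum\bar h_m/\delta_m\le1/100$. On the compact convex set $\prod_m[0,\bar h_m]$, define a map by sending $h_m$ to the point of $[0,\bar h_m]$ nearest to
$$
h_m+\ell_m-|G_m(h)| .
$$
This map is continuous by Lemma 3.2, so it has a fixed point $h$.

If $\ell_m=0$, then $h_m=0$ and $|G_m|=0$. Suppose $\ell_m>0$. Then $h_m\ne0$, since otherwise $|G_m|=0$ and the map would increase this coordinate. If $0<h_m<\bar h_m$, the fixed point equation says $|G_m|=\ell_m$. If $h_m=\bar h_m$, it says $|G_m|\le\ell_m$, while Lemma 3.1(4) gives the opposite inequality. Thus all gaps have the prescribed lengths.

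Finally, $h_m\le C|m|^\tau\ell_m$, so
$$
\|h\|_{s-\tau}\le C\sum|m|^s\ell_m,\qquad s-\tau>\tau .
$$
Propositions 4.3 and 4.4 give the operator and all the stated regularity properties. ∎

*Proof of Theorem 1.2(2).* Apply Theorem 1.1(3) with exponent $\sigma$. It gives $\|h\|_{s-\tau}\le C\sum|m|^s|G_m|<\infty$. Now apply Theorem 1.1(2) with exponent $s-\tau$. ∎

*Proof of Corollary 1.3.* We may subtract the mean of $V$. By Cai [3], for $k>35\tau+2$ and small $V$, the spectrum is purely absolutely continuous and $L$ is $\frac12$-Hölder continuous. Hence $L=0$ on $\Sigma$, and $h_m\le C|G_m|^{1/2}$.

By [4, Theorem 1.1(1)], $|G_m|\le|m|^{-(k-34\tau)}$. Since $(k-34\tau)/2>\tau+d$, we have $\|h\|_\sigma<\infty$ for some $\sigma>\tau$. Part (1) now follows from Theorem 1.2(2), and from Theorem 1.1 in the exponential case.

In part (2), necessarily $r>k$. If $|G_m|<|m|^{-t}$ for all but finitely many $m$, choose $s$ with $r+\tau<s<t-d$. Then part (1) gives $V\in C^r$, a contradiction. ∎

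**Remark 6.1.** The same argument applies to the almost Mathieu operator with Diophantine frequency and coupling $0<|\lambda|<1$. Its Lyapunov exponent vanishes on the spectrum and is Hölder continuous [2], and its gaps decay exponentially [13, 16]. Hence every reflectionless Jacobi matrix with the same spectrum is analytic and quasi-periodic with frequency $\alpha$.

### 6.2. Optimality

*Proof of Theorem 1.2(3).* Let $n_0=(1,0,\dots,0)$ and $h_{n_0}=1$. We add slits with labels $m_j=n_0+q_j$ and heights
$$
h_{m_j}=2^{-j}|q_j|^{-(s-\tau)} .
$$
All other heights are zero. The vectors $q_j$ are chosen inductively from the sequence in the hypothesis. Changing their signs if necessary, we arrange that
$$
0<u_{n_0}-u_{m_j}\le C|q_j|^{-\tau}.
$$
Clearly $\|h\|_{s-\tau}<\infty$. We take all $\zeta_m=1$.

*The gap lengths.* The normalization of $E$ shows that $|G_m|$ is the limit, as $y\to\infty$, of $\pi e^y$ times the harmonic measure of the $m$-th slit from $\pi/2+iy$. Deleting other slits can only increase it.

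Let $E_0$ be the conformal map for the single slit $n_0$. Near the left foot of that slit, a right angle is opened to a straight angle, so $|E_0'(w)|\le C|w-u_{n_0}|$. The image of the slit $m_j$ under $E_0$ thus lies in a half-disc of radius $Ch_{m_j}|q_j|^{-\tau}$. It follows that
$$
|G_{m_j}|\le C\,2^{-j}|q_j|^{-s},
$$
and hence $\sum|m|^s|G_m|<\infty$.

*Adding one slit.* Fix the finite comb obtained before step $j$, with associated functions $\chi$, $\Lambda$ and $a$. Write $m=n_0+q$, and use tildes for the comb with this additional slit. The estimates below hold as $|q|\to\infty$, uniformly in $\theta$.

Apply Cauchy's theorem to $\tilde\chi\chi^\#$ on both half-cylinders. The old slits cancel by (4.6), which leaves
$$
\tilde\Lambda-\Lambda=-\frac i{2\pi}\int_{S_m}\tilde f\,\chi^\#\,dy . \tag{6.1}
$$
The blocks of $\mathsf K$ that involve $S_m$ have norm $O(\epsilon_m^{1/2})=o(1)$ on $L^2$. Eliminating the old components from (4.4) therefore gives
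$$
\tilde f|_{S_m}=-2\big(U+\mathsf H+o(1)\big)^{-1}\big(\chi|_{S_m}\big).
$$

By (4.1), $\chi$ continues holomorphically through the left side of the slit $n_0$. Put $\chi_0(\theta)=\chi(u_{n_0}-0;\zeta(\theta))$. Then $\chi|_{S_m}=(\chi_0,\overline{\chi_0})^T+o(1)$ uniformly.

Since $\mathsf H$ anticommutes with $y\mapsto-y$, we have
$$
\int_{-h_m}^{h_m}(U+\mathsf H)^{-1}1\,dy=-\kappa h_mU,\qquad\kappa=\big\langle(1+\mathsf H^2)^{-1}1,1\big\rangle_{L^2(-1,1)}>0 .
$$
Substituting in (6.1) yields
$$
\tilde\Lambda-\Lambda=\frac{2\kappa}\pi h_m\operatorname{Im}\big(e^{-2\pi i\langle m,\theta\rangle}\overline{\chi_0}^{\,2}\big)+o(h_m).
$$
By (4.1) and (4.5), $\chi_0=e^{-2\pi i\theta_1}\overline{\chi_0}$. Put $Y=|\chi_0|^2/\Lambda$. Using (4.9) and the fact that $\langle q,\alpha\rangle\to0$ modulo $1$, we obtain
$$
\log\tilde a-\log a=\frac\kappa\pi h_m\sin(2\pi\langle q,\theta\rangle)\,\big(Y(\theta+\alpha)-Y(\theta)\big)+o(h_m). \tag{6.2}
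$$

The continuous function $Y$ is not constant. Indeed, $\chi_0$ has a zero, because otherwise $\chi_0/\overline{\chi_0}=e^{-2\pi i\theta_1}$ would have even winding number. On the other hand, (2.1) and $N=N_h$ give $\int g_{00}\,d\theta=iw'$. By (4.10), this means $\int\Psi_0(w)\Psi_0(-w)\,d\theta=1$. Letting $w$ tend to the foot of the slit gives $\int Y=1$.

Hence $Y(\cdot+\alpha)-Y$ has a nonzero Fourier coefficient, at some $n_j$ that does not depend on $q$. The old coefficient $a$ is analytic. So (6.2) implies, for large $q$,
$$
\big|\widehat{\log\tilde a}(q+n_j)\big|\ge c_j\,2^{-j}|q|^{-(s-\tau)},
$$
with $c_j>0$ independent of $q$.

*The limit.* Choose $q_j$ so large that $|q_j|\ge2|n_j|$ and the last bound exceeds $2|q_j|^{-(s-\tau)-1/j}$. By (6.2), we can also require that each later step changes $\log a$ so little that, in total, this Fourier coefficient loses less than half of that bound.

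The truncations of $\mathsf K$ converge in norm. By (4.4) and (4.8), the coefficients of the finite combs converge uniformly to those of the full comb. The limiting coefficient therefore satisfies
$$
\big|\widehat{\log a}(q_j+n_j)\big|\ge|q_j|^{-(s-\tau)-1/j}\qquad\text{for all }j .
$$
Since $a$ is positive, it cannot belong to $C^r$ for any $r>s-\tau$. ∎
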